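\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rdiv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Multiplicity of optimal eigenvalues]{Multiplicity of optimal Dirichlet eigenvalues for minimizers without cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study sets that minimize the $k$-th Dirichlet eigenvalue at fixed volume. For all $k\ge2$ and in all dimensions $n\ge2$, we prove the conjectured identity $\lambda_{k-1}=\lambda_k$ for every minimizer without inward cusps, and for every local minimizer of class $C^{1,\alpha}$.
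\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
Let $n\ge2$ and $k\ge2$, and let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be the eigenvalues of the Dirichlet Laplacian in $\Omega\subset\bR^n$. Our subject is the scale invariant functional
\[
J(\Omega)=|\Omega|^{2/n}\lambda_k(\Omega).
\]
An \emph{absolute minimizer} minimizes $J$ among quasi-open sets of finite positive measure. Such sets exist \cite{B,MP} and are bounded \cite{B}. A bounded open set $\Omega$ is a \emph{local minimizer} if, for each $X\in C_c^\infty(\bR^n;\bR^n)$, the function $t\mapsto J((\mathrm{id}+tX)(\Omega))$ has a local minimum at $t=0$.

A well-known conjecture, Open Problem 1 in Henrot's book \cite{H}, asserts that minimizers satisfy
\begin{equation}\label{conj}
\lambda_{k-1}(\Omega)=\lambda_k(\Omega).
\end{equation}
For absolute minimizers with $k=2$ this follows from the Hong--Krahn--Szeg\H o inequality. For larger $k$ it is supported by computations \cite{O,AF}. If \eqref{conj} fails for a smooth minimizer, then $\lambda_k$ is simple and its eigenfunction solves the Bernoulli-type problem
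\begin{equation}\label{over}
\Delta u+\lambda_ku=0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=\mathrm{const}\ \text{ on }\partial\Omega;
\end{equation}
see \cite{EI} and \cite[Section 2.5]{H}. Since $u$ changes sign, the method of moving planes does not apply. Local minimality of balls and of unions of balls is studied in \cite{WK,Be,DZ}, and the regularity of absolute minimizers in \cite{BMPV,KL}. For $k\ge3$ we know of no earlier proof of \eqref{conj}, even for smooth minimizers in the plane.

Call $x$ a \emph{cusp point} of $\Omega$ if
\[
|B_r(x)\setminus\Omega|>0\ \text{ for all }r>0,\qquad\text{and}\qquad\lim_{r\to0}r^{-n}|B_r(x)\setminus\Omega|=0 .
\]
Lipschitz sets, and more generally sets with exterior corkscrews, have no cusp points. We prove \eqref{conj}, for all $n\ge2$ and $k\ge2$, for
\begin{enumerate}[(i)]
\item every local minimizer of class $C^{1,\alpha}$;
\item every absolute minimizer without cusp points.
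\end{enumerate}

Our use of a quotient resembles the reduction method for weakly coupled systems used by Fotouhi and Shahgholian \cite{FS}, which goes back to \cite{CSY,MTV}. When several functions share a free boundary, their quotients are regular up to that boundary, and the system can be studied through a scalar Bernoulli problem for one component. Here the system is the pair of eigenfunctions $(u_{k-1},u_k)$, and the scalar problem is \eqref{over}. Our main step is to put the quotient into the domain variation formula. We move the boundary with the $n$ velocities $(u_{k-1}/u_k)e_i$ and add the second variations. The sum contains no curvature terms, and for $n\ge3$ a spectral sum rule shows that it is negative. In the plane we finish with a count of Neumann eigenvalues.

Several ingredients are borrowed. Derivatives of eigenfunctions are used as test functions in \cite{LW}, and sums over the components of a one-form are used for minimal surfaces in \cite{Ros,Sa}. The sum rule is that of Thomas, Reiche and Kuhn; see \cite{HS}. The planar argument uses the vector fields of Rohleder \cite{Roh} and the counting method of Friedlander and Filonov \cite{Fr,Fi}.

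\begin{remark}
We do not prove \eqref{conj} for minimizers that have cusp points. The regularity theory in \cite{KL} does not exclude such points, and we do not know whether they occur. No other regularity is assumed in (ii); in particular, conical singularities are allowed.
\end{remark}

\subsection{Notation}
We write $u_1,u_2,\dots$ for an orthonormal basis of $L^2(\Omega)$ made of real Dirichlet eigenfunctions, extended by zero. They are bounded. The $L^2$-norm is $\|\cdot\|$, the outer normal is $\nu$, and $e_1,\dots,e_n$ is the standard basis of $\bR^n$. We set
\[
u=u_k,\quad\lambda=\lambda_k(\Omega),\quad a=\lambda_k(\Omega)-\lambda_{k-1}(\Omega),\quad\Lambda=\frac{2\lambda}{n|\Omega|},\quad\gamma=\frac{n+2}{4\lambda},
\]
and
\[
A(f,g)=\int\nabla f\cdot\nabla g-\lambda fg\,dx .
\]
By convexity of $s\mapsto s^{-2/n}$,
\begin{equation}\label{pen}
J(\Omega')\ge J(\Omega)\quad\text{implies}\quad\lambda_k(\Omega')+\Lambda|\Omega'|\ge\lambda+\Lambda|\Omega| .
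\end{equation}

\subsection{Plan of the paper}
We assume that $a>0$ and look for a contradiction. Section \ref{sec:reg} reduces absolute minimizers without cusps to a one-phase problem and bounds the quotient $u_{k-1}/u_k$ (Proposition \ref{prop:reg}). Section \ref{sec:var} contains the first and second variations (Lemmas \ref{lem:first} and \ref{lem:second}). The contradiction is reached in Section \ref{sec:high} for $n\ge3$ and in Section \ref{sec:plane} for $n=2$. The main results, Theorems \ref{thm:local} and \ref{thm:global}, are collected in Section \ref{sec:main}. Appendix \ref{app} proves an almost minimality property of $u_k$.

\section{Regularity of absolute minimizers}\label{sec:reg}

\begin{definition}
A bounded open set $\Omega$ is \emph{almost smooth} if there is a compact set $\Sigma\subset\partial\Omega$ with $\cH^{n-2}(\Sigma)=0$ such that, near each point of $\partial\Omega\setminus\Sigma$, the set $\Omega$ is the region on one side of a $C^{1,\alpha}$ graph for some $\alpha>0$. For $n=2$ this means that $\Sigma=\emptyset$.
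\end{definition}

Let $F(v,B)=\int_B|\nabla v|^2+\Lambda|\{v\ne0\}\cap B|$. A function $v\in H^1(\bR^n)$ is an \emph{almost minimizer} if $F(v,B)\le(1+Cr)F(\tilde v,B)$ for all balls $B$ of radius $r\le r_0$ and all $\tilde v\in v+H_0^1(B)$. We use three known results.

\begin{enumerate}[(R1)]
\item An almost minimizer $v$ is locally Lipschitz. If $x$ is in the closure of $\{\pm v>0\}$, then $\sup_{B_r(x)}v^\pm\ge cr$ for some $c>0$ and all small $r$ \cite{DT}.
\item Suppose that an almost minimizer $v$ is nonnegative in a ball. In that ball, $\{v>0\}$ is locally the region on one side of a $C^{1,\alpha}$ graph, except at a relatively closed subset of $\partial\{v>0\}$. This subset has Hausdorff dimension at most $n-5$, and is empty if $n\le4$ \cite{DS}.
\item Let $U^\pm\ge0$ be continuous subharmonic functions in $\bR^d$ with $U^+U^-=0$ and $U^\pm(0)=0$. Then
\[
r^{-4}\int_{B_r}\frac{|\nabla U^+|^2}{|y|^{d-2}}\,dy\int_{B_r}\frac{|\nabla U^-|^2}{|y|^{d-2}}\,dy
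\]
is nondecreasing in $r$. If it is a positive constant, then $U^\pm=c_\pm(y\cdot e)^\pm$ for a unit vector $e$ and constants $c_\pm>0$; see \cite{ACF} and \cite[Chapter 2]{PSU}.
\end{enumerate}

\begin{proposition}\label{prop:reg}
Let $\Omega$ be an absolute minimizer with $a>0$ and without cusp points. Then
\[
\Omega^*=\{x:|B_r(x)\setminus\Omega|=0\text{ for some }r>0\}
\]
is an almost smooth absolute minimizer with $\lambda_{k-1}(\Omega^*)<\lambda_k(\Omega^*)$. Its eigenfunctions satisfy $|u_{k-1}|\le C|u_k|$ near $\partial\Omega^*$, and $\nabla u_{k-1}$ is bounded.
\end{proposition}

\begin{proof}
{\bf Step 1:} (Passing to $\Omega^*$.)
By Lemma \ref{lem:almost}, $u$ is an almost minimizer and $u\ne0$ a.e. in $\Omega$. By (R1) the set $\{u\ne0\}$ is open, so it is contained in $\Omega^*$. Since also $|\Omega^*\setminus\Omega|=0$, the open set $\Omega^*$ agrees with $\Omega$ up to a null set. In particular it is bounded.

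As there are no cusp points, $\bR^n\setminus\Omega$ has positive upper density at every $x\notin\Omega^*$. A function in $H_0^1(\Omega)$ therefore vanishes at all its Lebesgue points outside $\Omega^*$, and hence quasi-everywhere outside $\Omega^*$. Thus $H_0^1(\Omega)\subset H_0^1(\Omega^*)$, and $\lambda_m(\Omega^*)\le\lambda_m(\Omega)$ for all $m$. By minimality, equality holds for $m=k$. So $\Omega^*$ is an absolute minimizer with $\lambda_{k-1}<\lambda_k$.

From now on we write $\Omega$ for $\Omega^*$ and use its eigenfunctions, to which Lemma \ref{lem:almost} applies again.

\medskip
{\bf Step 2:} (Reduction to one phase.)
Suppose that a point of $\partial\Omega$, say the origin, lies in the closures of both $\{u>0\}$ and $\{u<0\}$. The functions
\[
U^\pm(x,t)=e^{\sqrt\lambda\,t}u^\pm(x)
\]
are locally Lipschitz in $\bR^{n+1}$ and harmonic where they are positive. Hence they are subharmonic.

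Every sequence $r\to0$ has a subsequence along which $U^\pm(r\,\cdot)/r$ converge locally uniformly. The convergence also holds in $H^1_{\rm loc}$, because the Laplacians are locally bounded measures. The limits are independent of $t$, and both are nonzero by (R1). By the monotonicity in (R3), the functional in (R3) is constant for the limit pair. So the limits are $c_\pm(x\cdot e)^\pm$ with $c_\pm>0$. It follows that $\{u\ne0\}$ has density one at the origin, which is then a cusp point. This is a contradiction.

Thus each point of $\partial\Omega$ is the center of a ball $B$ in which $u\ge0$ or $u\le0$. Since $u\ne0$ a.e. in $\Omega$, the strong maximum principle gives $\Omega\cap B=\{|u|>0\}\cap B$. By (R2), $\Omega$ is almost smooth.

\medskip
{\bf Step 3:} (The quotient.)
Let $d(x)=\dist(x,\partial\Omega)$ and $D=\{x\in\Omega:d(x)<\delta\}$. Choose $\delta$ so small that $u\ne0$ in $\overline D\cap\Omega$ and $\lambda_1(D)>\lambda$. Then choose $C$ with $|u_{k-1}|<C|u|$ on the compact set $\Omega\cap\{d=\delta\}$.

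The function $h=(|u_{k-1}|-C|u|)^+$, restricted to $D$, belongs to $H_0^1(D)$. In $D$ we have $-\Delta|u_{k-1}|\le\lambda|u_{k-1}|$ and $-\Delta|u|=\lambda|u|$. Hence $\int_D|\nabla h|^2\le\lambda\int_Dh^2$, and so $h=0$. Since $u$ is Lipschitz, we get $|u_{k-1}|\le C|u|\le C'd$ in $D$. Interior gradient estimates now bound $\nabla u_{k-1}$.
\end{proof}

\section{Domain variations}\label{sec:var}

In Sections \ref{sec:var}--\ref{sec:plane} we work under the following hypothesis.
\begin{itemize}
\item[(H)] $\Omega$ is an almost smooth local minimizer, $a>0$, and $\nabla u_{k-1}\in L^\infty(\Omega)$.
\end{itemize}
Let $\Phi_t=\mathrm{id}+tX$ and $\Omega_t=\Phi_t(\Omega)$. For small $t$, the eigenvalues of $\Omega_t$ are those of the pair of forms
\[
E_t(v)=\int_\Omega|(D\Phi_t)^{-T}\nabla v|^2\det D\Phi_t,\qquad M_t(v)=\int_\Omega v^2\det D\Phi_t
\]
on $H_0^1(\Omega)$. These forms are analytic in $t$. We write $E_t-\lambda M_t=A+tA_1+t^2A_2+O(t^3)$, where
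\[
A_1(v,v)=\int_\Omega(|\nabla v|^2-\lambda v^2)\rdiv X-2\nabla v\cdot DX\,\nabla v .
\]
For smooth sets the next lemma is known \cite{EI,H}.

\begin{lemma}\label{lem:first}
Assume {\rm(H)}. Then $\lambda$ is simple, $\partial\Omega\setminus\Sigma$ is of class $C^\infty$, and $|\nabla u|^2=\Lambda$ on $\partial\Omega\setminus\Sigma$. Moreover,
\begin{equation}\label{iso}
\|\partial_eu\|^2=\lambda/n\qquad\text{for every unit vector }e .
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be any normalized eigenfunction for $\lambda$. Take $v=g+su$ with $g\in\spn(u_1,\dots,u_{k-1})$ and $\|g\|^2+s^2=1$. Then $M_t(v)=1+O(t)$ and
\[
(E_t-\lambda M_t)(v)\le-a\|g\|^2+tA_1(u,u)+C|t|\,\|g\|+Ct^2\le tA_1(u,u)+C't^2 .
\]
By the min-max principle, $\lambda_k(\Omega_t)\le\lambda+tA_1(u,u)+O(t^2)$. Using \eqref{pen} for both signs of $t$, we obtain
\begin{equation}\label{stat}
A_1(u,u)+\Lambda\int_\Omega\rdiv X=0 .
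\end{equation}
The choice $X=(e\cdot x)e$ on $\overline\Omega$ gives \eqref{iso}.

The tensor $(|\nabla u|^2-\lambda u^2+\Lambda)I-2\nabla u\otimes\nabla u$ is divergence free in $\Omega$. By Schauder estimates it is continuous up to $\partial\Omega\setminus\Sigma$, where it maps $\nu$ to $(\Lambda-|\nabla u|^2)\nu$. Hence \eqref{stat} gives $|\nabla u|^2=\Lambda$ on the nonempty set $\partial\Omega\setminus\Sigma$.

This holds for every normalized eigenfunction for $\lambda$. If $\lambda$ were multiple, one of them would have zero normal derivative at a given point of $\partial\Omega\setminus\Sigma$. So $\lambda$ is simple. Finally, a $C^{1,\alpha}$ free boundary for \eqref{over}, with a nonzero constant, is smooth by the partial hodograph transform and Schauder theory \cite{KN}.
\end{proof}

Let $\cW$ be the Hilbert space of fields $V\in L^2(\Omega;\bR^n)$ for which $\rdiv V$ and $\curl V=(\partial_iV^j-\partial_jV^i)_{i<j}$ belong to $L^2(\Omega)$. On $\cW$ we define
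\[
\cA(V,W)=\int_\Omega\rdiv V\rdiv W+\curl V\cdot\curl W-\lambda V\cdot W .
\]
For $G,G'\in H_0^1(\Omega;\bR^n)$, integration by parts gives $\cA(G,G')=\sum_iA(G^i,G'^i)$. Let $\beta_m(V)\in\bR^n$ be the vector with components $\cA(V,u_me_i)$, and set
\[
S(V)=\cA(V,V)-\sum_{m\ne k}\frac{|\beta_m(V)|^2}{\lambda_m-\lambda}-2\beta_k(V)\cdot\int_\Omega uV-\gamma|\beta_k(V)|^2 .
\]
The functional $g\mapsto\cA(V,ge_i)$ is bounded on $H_0^1(\Omega)$, so $\sum_m|\beta_m(V)|^2/\lambda_m\le C\|V\|_\cW^2$. Hence $S$ is continuous on $\cW$. Let $\cV$ be the closure in $\cW$ of
\[
\{\varphi\nabla u+G:\ \varphi\in C_c^\infty(\bR^n),\ G\in H_0^1(\Omega;\bR^n)\}.
\]

\begin{lemma}\label{lem:second}
Assume {\rm(H)}. Then $S(V)\ge0$ for all $V\in\cV$.
\end{lemma}

\begin{proof}
{\bf Step 1:} (One direction.)
Let $X=\varphi e_i$. Then $\det D\Phi_t=1+t\partial_i\varphi$, so $|\Omega_t|=|\Omega|(1+t\sigma)$ for a constant $\sigma$. Also
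\[
E_t(v)=\int_\Omega(1+t\partial_i\varphi)|\nabla v|^2-2t\,\partial_iv\,\nabla\varphi\cdot\nabla v+\frac{t^2(\partial_iv)^2|\nabla\varphi|^2}{1+t\partial_i\varphi}.
\]
Therefore $A_2(u,u)=\int(\partial_iu)^2|\nabla\varphi|^2$, and for $g\in H_0^1(\Omega)$,
\[
A_1(u,g)=\int_\Omega\partial_i\varphi\,(\nabla u\cdot\nabla g-\lambda ug)-\partial_iu\,\nabla\varphi\cdot\nabla g-\partial_ig\,\nabla\varphi\cdot\nabla u .
\]
Since $\lambda$ is simple, the eigenvalue and eigenfunction are analytic in $t$ \cite[Chapter VII]{K}. Write them as $\lambda+t\e_1+t^2\e_2+\dots$ and $u+tv_1+\dots$, with $v_1\perp u$. The terms of order $t$ in the eigenvalue equation give
\[
\e_1=A_1(u,u),\qquad v_1=-\sum_{m\ne k}\frac{A_1(u,u_m)}{\lambda_m-\lambda}\,u_m .
\]
The terms of order $t^2$, tested with $u$, give
\[
\e_2=A_2(u,u)-\sum_{m\ne k}\frac{A_1(u,u_m)^2}{\lambda_m-\lambda}-\e_1\int u^2\partial_i\varphi .
\]
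Now
\[
\log\frac{J(\Omega_t)}{J(\Omega)}=t\Big(\frac{\e_1}\lambda+\frac{2\sigma}n\Big)+t^2\Big(\frac{\e_2}\lambda-\frac{\e_1^2}{2\lambda^2}-\frac{\sigma^2}n\Big)+O(t^3).
\]
By minimality the first bracket is zero and the second is nonnegative. Eliminating $\sigma$, we get
\begin{equation}\label{eps}
\e_2-\gamma\e_1^2\ge0 .
\end{equation}

\medskip
{\bf Step 2:} (Summing over the directions.)
Let $V=\varphi\nabla u$. Then $\rdiv V=\nabla\varphi\cdot\nabla u-\lambda\varphi u$ and $\curl V=\nabla\varphi\wedge\nabla u$. Since $A(u,\varphi^2u)=0$,
\[
\cA(V,V)=\int|\nabla\varphi|^2|\nabla u|^2-\lambda A(u,\varphi^2u)=\int|\nabla\varphi|^2|\nabla u|^2 .
\]
For $g\in H_0^1(\Omega)$ we have
\[
\cA(V,ge_i)=\int\partial_ig\,\nabla\varphi\cdot\nabla u+\partial_iu\,\nabla\varphi\cdot\nabla g-\partial_i\varphi\,\nabla u\cdot\nabla g-\lambda\varphi\,\partial_i(ug).
\]
Integrating the last term by parts, we see that this equals $-A_1(u,g)$ for $X=\varphi e_i$. Finally, $\int u^2\partial_i\varphi=-2\int uV^i$. Hence the sum of the inequalities \eqref{eps} over $i=1,\dots,n$ is exactly $S(\varphi\nabla u)\ge0$.

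\medskip
{\bf Step 3:} (Adding $G$.)
Replace $V\in\cW$ by $V+u_m\xi$, where $\xi\in\bR^n$. Then $\cA(V,V)$ changes by $2\xi\cdot\beta_m+(\lambda_m-\lambda)|\xi|^2$, and $\beta_m$ changes by $(\lambda_m-\lambda)\xi$. The other $\beta_l$ stay the same, and $\int uV$ changes by $\delta_{mk}\xi$. Whether or not $m=k$, the value of $S$ is unchanged. By density, $S(V+G)=S(V)$ for all $G\in H_0^1(\Omega;\bR^n)$. The lemma follows from the continuity of $S$.
\end{proof}

\begin{lemma}\label{lem:quot}
Assume {\rm(H)}. Let $V\in\cW$ be bounded, smooth in $\overline\Omega\setminus\Sigma$, and parallel to $\nu$ on $\partial\Omega\setminus\Sigma$. Then $V\in\cV$. In particular $\nabla u_{k-1}\in\cV$.
\end{lemma}

\begin{proof}
The set $\Sigma$ has zero capacity. So there are smooth functions $0\le\zeta_l\le1$, vanishing near $\Sigma$, with $\zeta_l\to1$ a.e. and $\|\nabla\zeta_l\|\to0$. Since $V$ is bounded, $\zeta_lV\to V$ in $\cW$.

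By Lemma \ref{lem:first}, the quotient $\zeta_l(V\cdot\nu)/\partial_\nu u$ is smooth and compactly supported in $\partial\Omega\setminus\Sigma$. Extend it to $\varphi_l\in C_c^\infty(\bR^n\setminus\Sigma)$. The field $\zeta_lV-\varphi_l\nabla u$ is smooth up to the boundary, and vanishes on $\partial\Omega$ and near $\Sigma$. Hence it lies in $H_0^1(\Omega;\bR^n)$, and $\zeta_lV\in\cV$.
\end{proof}

For $V=\nabla u_{k-1}$, the amplitude $\varphi_l$ is the boundary value of $\zeta_lu_{k-1}/u_k$. This is the deformation described in the introduction.

\section{Dimensions three and higher}\label{sec:high}

\begin{proposition}\label{prop:high}
Hypothesis {\rm(H)} implies
\begin{equation}\label{final}
(n-3)\lambda+\tfrac14(n-1)(n-2)\,a\le0 .
\end{equation}
In particular, {\rm(H)} cannot hold when $n\ge3$.
\end{proposition}

\begin{proof}
Put $w=u_{k-1}$, $\mu=\lambda_{k-1}=\lambda-a$, and
\[
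T_m=\int_\Omega u_m\nabla w\in\bR^n,\qquad s_m=\frac{\lambda_m-\mu}a,\qquad I=\{m\ne k:\lambda_m\ne\mu\}.
\]
There is no eigenvalue in $(\mu,\lambda)$, and $\lambda$ is simple. Hence $s_m\notin[0,1]$ for $m\in I$.

\medskip
{\bf Step 1:} (Two sum rules.)
We have $x_iw\in H_0^1(\Omega)$ and $(-\Delta-\mu)(x_iw)=-2\partial_iw$. Thus
\[
(\lambda_m-\mu)\int x\,w\,u_m=-2T_m .
\]
In particular $T_m=0$ when $\lambda_m=\mu$. Parseval's identity gives $\sum_m|T_m|^2=\|\nabla w\|^2=\mu$ and
\[
\sum_{\lambda_m\ne\mu}\frac{|T_m|^2}{\lambda_m-\mu}=-\frac12\int w\,x\cdot\nabla w=\frac n4 .
\]
Separating the term $m=k$, we obtain
\begin{equation}\label{sums}
\sum_{m\in I}|T_m|^2=\mu-|T_k|^2,\qquad\sum_{m\in I}\frac{|T_m|^2}{s_m}=\frac{na}4-|T_k|^2 .
\end{equation}

\medskip
{\bf Step 2:} (The second variation.)
The field $V=\nabla w$ has $\rdiv V=-\mu w$ and $\curl V=0$. Therefore
\[
\cA(V,V)=-a\mu,\qquad\beta_m(V)=-aT_m,\qquad\int uV=T_k .
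\]
By Lemmas \ref{lem:second} and \ref{lem:quot},
\[
0\le\frac{S(V)}a=-\mu-\sum_{m\in I}\frac{|T_m|^2}{s_m-1}+(2-\gamma a)|T_k|^2 .
\]
With the first identity in \eqref{sums}, this becomes
\begin{equation}\label{stab}
\sum_{m\in I}\frac{s_m}{s_m-1}|T_m|^2\le(1-\gamma a)|T_k|^2 .
\end{equation}

\medskip
{\bf Step 3:} (Conclusion.)
For $s\notin[0,1]$,
\[
\frac s{s-1}-\frac1s=1+\frac1{s(s-1)}>1 .
\]
Take $s=s_m$, multiply by $|T_m|^2$, and sum over $I$. By \eqref{sums} and \eqref{stab},
\begin{equation}\label{three}
\mu+\frac{na}4\le(3-\gamma a)|T_k|^2 .
\end{equation}
In particular $3-\gamma a>0$ and $T_k\ne0$. With $e=T_k/|T_k|$, identity \eqref{iso} gives
\[
|T_k|^2=\Big(\int w\,\partial_eu\Big)^2\le\frac\lambda n .
\]
Inserting this in \eqref{three}, we find
\[
\lambda-a+\frac{na}4\le\frac{3\lambda}n-\frac{(n+2)a}{4n},
\]
which is \eqref{final}.
\end{proof}

\section{The planar case}\label{sec:plane}

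In this section $n=2$ and (H) holds. By Lemma \ref{lem:first}, $\Omega$ is smooth, and $\partial_\nu u$ is a nonzero constant on each boundary curve. So $u$ is nontrivial in every component of $\Omega$. Since $\lambda$ is simple, $\Omega$ is connected.

Let $s$ be arclength on $\partial\Omega$ and $\tau$ the unit tangent. Define the curvature $\kappa$ by $\partial_s\nu=\kappa\tau$ and $\partial_s\tau=-\kappa\nu$. Set
\[
\cK=\{f\in C^\infty(\overline\Omega):\Delta f+\lambda f=0\},\qquad Q(f,g)=\int_{\partial\Omega}f(\partial_\nu g+\kappa g)\,ds .
\]
By Green's formula, $Q$ is symmetric on $\cK$. By the Fredholm alternative, the traces of the elements of $\cK$ are exactly the smooth functions $z$ with $\int_{\partial\Omega}z\,\partial_\nu u=0$. The trace determines the element up to a multiple of $u$.

We need the classical scalar form of the second variation; see \cite[Chapter 5]{HP} for the shape derivatives used in its proof.

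\begin{lemma}\label{lem:Q}
We have $Q(g,g)\ge0$ for all $g\in\cK$.
\end{lemma}

\begin{proof}
Choose $X$ with $X=-(g/\partial_\nu u)\nu$ on $\partial\Omega$. Let $u^t$ be the normalized $k$-th eigenfunction of $\Omega_t$ with $u^0=u$, and let $\dot u$ be its $t$-derivative at $t=0$. By Hadamard's formula, the derivative of $\lambda_k(\Omega_t)$ at $t=0$ is $\int_{\partial\Omega}g\,\partial_\nu u=0$. Hence $\dot u\in\cK$. Its trace is $-(X\cdot\nu)\partial_\nu u=g$, so $\dot u-g$ is a multiple of $u$.

By \eqref{pen}, the function $P(t)=\lambda_k(\Omega_t)+\Lambda|\Omega_t|$ has a local minimum at $t=0$. We have
\[
P'(t)=\int_{\partial\Omega_t}(\Lambda-|\nabla u^t|^2)\,(X\circ\Phi_t^{-1})\cdot\nu_t\,ds .
\]
The first factor vanishes at $t=0$, and $D^2u(\nu,\nu)=-\kappa\,\partial_\nu u$ on $\partial\Omega$. Therefore
\begin{align*}
0\le P''(0)&=-\int_{\partial\Omega}\big(2\nabla u\cdot\nabla\dot u+X\cdot\nabla|\nabla u|^2\big)X\cdot\nu\,ds\\
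&=2\int_{\partial\Omega}g(\partial_\nu\dot u+\kappa g)\,ds=2Q(g,g).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:reilly}
Every $f\in\cK$ satisfies
\begin{equation}\label{lyap}
\int_{\partial\Omega}\partial_\nu f\,(2\partial_s^2f+\lambda f)\,ds\le0 .
\end{equation}
If in addition $\partial_\nu f=0$ on $\partial\Omega$, then $\partial_s^2f+\lambda f=0$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Write $p=\partial_\nu f$. On $\partial\Omega$ we have
\[
D^2f(\nu,\tau)=\partial_sp-\kappa\,\partial_sf,\qquad D^2f(\nu,\nu)=-\lambda f-\partial_s^2f-\kappa p .
\]
Hence
\begin{equation}\label{vec}
(\partial_\nu+\kappa)\nabla f=(\partial_sp)\,\tau-(\partial_s^2f+\lambda f)\,\nu .
\end{equation}
Take the scalar product with $\nabla f=(\partial_sf)\tau+p\nu$, and integrate by parts along $\partial\Omega$. This gives
\[
\sum_{i=1}^2Q(\partial_if,\partial_if)=-\int_{\partial\Omega}p\,(2\partial_s^2f+\lambda f)\,ds .
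\]
Since $\partial_if\in\cK$, Lemma \ref{lem:Q} yields \eqref{lyap}.

If $p=0$, both terms on the left vanish. As $Q$ is nonnegative, it follows that $Q(g,\partial_if)=0$ for all $g\in\cK$. By the description of the traces of $\cK$, we get $(\partial_\nu+\kappa)\nabla f=(\partial_\nu u)\,\xi$ for a constant vector $\xi$. By \eqref{vec}, $\xi$ is parallel to $\nu$ at every boundary point. So $\xi=0$, and \eqref{vec} gives the second claim.
\end{proof}

\begin{proposition}\label{prop:plane}
Hypothesis {\rm(H)} cannot hold when $n=2$.
\end{proposition}

\begin{proof}
Let $\psi_1,\dots,\psi_N$ be orthonormal Neumann eigenfunctions of $\Omega$ corresponding to all Neumann eigenvalues strictly below $\lambda$, with $\psi_1$ constant.

\medskip
{\bf Step 1:} ($N\le k+2$.)
Consider the fields $V=\nabla g+\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[
g\in\spn(u_1,\dots,u_{k-1}),\qquad\psi\in\spn(\psi_2,\dots,\psi_N).
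\]
They are smooth, and normal along $\partial\Omega$, so they belong to $\cV$ by Lemma \ref{lem:quot}. Since $\int\nabla g\cdot\nabla^\perp\psi=0$, they form a space of dimension $k+N-2$, and
\[
\cA(V,V)=\|\Delta g\|^2-\lambda\|\nabla g\|^2+\|\Delta\psi\|^2-\lambda\|\nabla\psi\|^2<0\qquad\text{for }V\ne0 .
\]
If $k+N-2>2k$, this space contains a field $V\ne0$ with $\beta_1(V)=\dots=\beta_k(V)=0$. Then $S(V)\le\cA(V,V)<0$, which contradicts Lemma \ref{lem:second}.

\medskip
{\bf Step 2:} (Four nonpositive boundary modes.)
Let $\Gamma$ be the outer boundary curve of $\Omega$, and $L$ its length. The Hong--Krahn--Szeg\H o inequality \cite[Chapter 4]{H} states that $\lambda_2(\Omega)|\Omega|\ge2\pi j^2$, where $j=2.404\ldots$ is the first zero of the Bessel function $J_0$. Together with $L^2\ge4\pi|\Omega|$, it gives
\begin{equation}\label{big}
\lambda L^2\ge8\pi^2j^2>32\pi^2 .
\end{equation}

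Let $Z$ be the four-dimensional space spanned by $\cos(2\pi ms/L)$ and $\sin(2\pi ms/L)$ on $\Gamma$, for $m=1,2$. We extend these functions by zero to the rest of $\partial\Omega$. The operator $K=2\partial_s^2+\lambda$ maps $Z$ to itself, and by \eqref{big} its eigenvalues on $Z$ are positive.

Each $z\in Z$ is orthogonal to $\partial_\nu u$, so it is the trace of a unique $f_z\in\cK$ with $f_z\perp u$. Define the symmetric form
\[
b(z,z')=\int_{\partial\Omega}z'\,\partial_\nu f_z\,ds=A(f_z,f_{z'}),
\]
where from now on the integral in $A$ is over $\Omega$. Inequality \eqref{lyap} says that $b(z,Kz)\le0$. We now use Lyapunov's argument. For $z_t=e^{-tK}z$,
\[
\frac d{dt}b(z_t,z_t)=-2b(z_t,Kz_t)\ge0,
\]
and $z_t\to0$ as $t\to\infty$. Hence $b(z,z)\le0$ for every $z\in Z$.

\medskip
{\bf Step 3:} (Conclusion.)
The functions $\psi=g+f_z$, with $g\in\spn(u_1,\dots,u_k)$ and $z\in Z$, form a subspace of $H^1(\Omega)$ of dimension $k+4$. Since $A(g,f_z)=0$, they satisfy
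\[
A(\psi,\psi)=A(g,g)+b(z,z)\le0 .
\]
By Step 1, some $\psi\ne0$ in this space is orthogonal to $\psi_1,\dots,\psi_N$. Expanding $\psi$ in Neumann eigenfunctions, we see that it is itself a Neumann eigenfunction with eigenvalue $\lambda$.

By Lemma \ref{lem:reilly}, its trace $z$ solves $\partial_s^2z+\lambda z=0$. But the eigenvalues of $-\partial_s^2$ on $Z$ are smaller than $\lambda/2$, so $z=0$. Then $\psi$ is a nonzero multiple of $u$ with zero normal derivative. This contradicts Lemma \ref{lem:first}.
\end{proof}

\section{Multiplicity of the optimal eigenvalue}\label{sec:main}

\begin{theorem}\label{thm:local}
Let $n\ge2$, $k\ge2$ and $\alpha>0$. Let $\Omega\subset\bR^n$ be a bounded open set of class $C^{1,\alpha}$, not necessarily connected. If $\Omega$ is a local minimizer of $|\Omega|^{2/n}\lambda_k(\Omega)$, then $\lambda_{k-1}(\Omega)=\lambda_k(\Omega)$.
\end{theorem}

\begin{proof}
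By Schauder estimates, $\nabla u_{k-1}$ is bounded. If $a>0$, then (H) holds with $\Sigma=\emptyset$. This contradicts Proposition \ref{prop:high} or Proposition \ref{prop:plane}.
\end{proof}

\begin{theorem}\label{thm:global}
Let $n\ge2$ and $k\ge2$, and let $\Omega\subset\bR^n$ minimize $\lambda_k$ among quasi-open sets of the same measure. If $\Omega$ has no cusp points, then $\lambda_{k-1}(\Omega)=\lambda_k(\Omega)$. In particular, this holds for every minimizer with Lipschitz boundary.
\end{theorem}

\begin{proof}
By scaling, $\Omega$ is an absolute minimizer of $J$. If $a>0$, then the set $\Omega^*$ of Proposition \ref{prop:reg} satisfies (H). Again this contradicts Proposition \ref{prop:high} or Proposition \ref{prop:plane}.
\end{proof}

\begin{remark}
Near the tip of an inward cusp, one expects $u_{k-1}$ to grow like the square root of the distance to the tip, while $u_k$ is Lipschitz. The quotient $u_{k-1}/u_k$ would then be unbounded on the boundary, and Lemma \ref{lem:quot} would not apply. This is why the method does not cover cusps.
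\end{remark}

\appendix
\section{An almost minimality lemma}\label{app}

The following lemma was used in Proposition \ref{prop:reg}. A related use of the spectral gap appears in \cite{BMPV}.

\begin{lemma}\label{lem:almost}
Let $\Omega$ be an absolute minimizer with $a>0$. There are $C,r_0>0$ such that, for every ball $B=B_r(x_0)$ with $r\le r_0$ and every $v\in u+H_0^1(B)$,
\begin{equation}\label{am}
\int_B|\nabla u|^2+\Lambda|\Omega\cap B|\le(1+Cr)F(v,B).
\end{equation}
Consequently $u$ is an almost minimizer, and $u\ne0$ a.e. in $\Omega$.
\end{lemma}

\begin{proof}
Let $E$ be the left side of \eqref{am}. Then $E\to0$ as $r\to0$, uniformly in $x_0$. By truncation we may assume $|v|\le\|u\|_{L^\infty}$. We may also assume $F(v,B)\le E$. The Poincar\'e inequality for $u-v$ in $W_0^{1,1}(B)$ gives
\[
\int_B|u^2-v^2|\le Cr\int_B(|\nabla u|+|\nabla v|)\le CrE .
\]
Put $\delta=A(v,v)$, the integral being over $\bR^n$. Since $A(u,u)=0$,
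\begin{equation}\label{delta}
\Big|\delta-\int_B(|\nabla v|^2-|\nabla u|^2)\Big|\le CrE,\qquad|\delta|\le CE .
\end{equation}
In particular $|\delta|\le a/2$ for small $r$.

Let $\eta$ be $0$ in $B$, $1$ outside $B_{\sqrt r}(x_0)$, and affine in $\log|x-x_0|$ in between. As $n\ge2$ and the eigenfunctions are bounded, $\eta u_m\to u_m$ in $H^1$ when $r\to0$, uniformly in $x_0$. So for small $r$ the space
\[
Y=\spn(\eta u_1,\dots,\eta u_{k-1})\subset H_0^1(\Omega)
\]
has dimension $k-1$, and every $g\in Y$ satisfies
\[
A(g,g)\le-\frac a2\|g\|^2,\qquad\Big|\int gu\Big|\le Cr^{n/2}\|g\| .
\]
Since $g$ vanishes in $B$, we have $\int gv=\int gu$ and $A(g,v)=A(g,u)=0$. Hence, for $s\in\bR$,
\[
A(g+sv,g+sv)\le\delta(\|g\|^2+s^2),\qquad\|g+sv\|^2=(1+O(r))(\|g\|^2+s^2).
\]

The $k$-dimensional space $Y+\bR v$ lies in $H_0^1(\Omega')$, where $\Omega'=(\Omega\setminus\overline B)\cup\{v\ne0\}$ is quasi-open. The min-max principle gives $\lambda_k(\Omega')\le\lambda+\delta+Cr|\delta|$. By \eqref{pen} and \eqref{delta},
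\[
0\le\delta+Cr|\delta|+\Lambda\big(|\{v\ne0\}\cap B|-|\Omega\cap B|\big)\le F(v,B)-E+CrE .
\]
This proves \eqref{am}. Since $F(u,B)\le E$, the function $u$ is an almost minimizer. Finally, the choice $v=u$ gives $\Lambda|\Omega\cap\{u=0\}\cap B|\le CrF(u,B)$. By the Lebesgue differentiation theorem, $|\Omega\cap\{u=0\}|=0$.
\end{proof}

\end{document}
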